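\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\unit}{\mathbb{I}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\RT}{\mathsf{G}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\br}[1]{\langle #1\rangle}

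\title{Non-semisimple Hermitian TQFTs for flat connections in complex simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simply connected complex simple Lie group $G$ we construct non-semisimple $(2+1)$-TQFTs for cobordisms with flat $G$-connections. They come from small quantum groups at odd roots of unity, extend the Costantino--Geer--Patureau-Mirand theories beyond abelian connections, and are Hermitian when the connection is unitary. The main step is to prove that the action of $G$ on the modules over the small quantum group has no anomaly, so that this category has a $G$-crossed ribbon extension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-semisimple topological quantum field theories (TQFTs) use the modules over a quantum group at a root of unity that the Witten--Reshetikhin--Turaev construction discards. These modules come in continuous families, and so the manifolds carry a background field. In the theories of \cite{CGP,BCGP,DR,DGP} this field is a cohomology class, that is, a flat connection with values in a torus. Geer, Lauda, Patureau-Mirand and Sussan \cite{GLPS} proved that these theories are Hermitian when the connection is unitary, and derived pseudo-Hermitian lattice models from the same categories.

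Up to isogeny, this torus is the maximal torus of a complex simple Lie group $G$ which acts on the underlying category. The connections of greatest geometric interest, such as holonomies of hyperbolic manifolds, are not abelian. In this article we construct the TQFT, with its Hermitian structure, for flat $G$-connections.

\subsection{Beyond abelian connections}
Kashaev and Reshetikhin \cite{KR} proposed invariants of tangles with a flat $G$-connection on the complement. For $SL_2$ they were constructed in \cite{BGPR} up to roots of unity, and McPhail-Snyder \cite{McP} removed this ambiguity for tangle exteriors. Related objects are the quantum hyperbolic invariants \cite{BB} and the representations of skein algebras attached to flat connections on a surface \cite{BW,FKL}. Theories of Turaev--Viro type with non-abelian grading were developed in \cite{GP,CGHP}; the quantum group examples of \cite{GP} are graded by a solvable group, the Poisson dual of $G$. Creutzig, Dimofte, Garner and Geer \cite{CDGG} predicted on physical grounds that the abelian theories are restrictions of a theory defined for flat $G$-connections.

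The obstacle is an anomaly. The group $G$ acts on the category $\cC$ of modules over the small quantum group \cite{AG,DEN}. A surgery theory requires a $G$-crossed braided extension of $\cC$, and the obstruction to it lies in the cohomology $H^4(G,\C^*)$ of $G$ as an abstract group \cite{ENO,DN2}. This cohomology group is poorly understood. Kinnear \cite{Kin} constructed the corresponding invertible four-dimensional theory over the character stack. To our knowledge, neither the extension nor the three-dimensional TQFT has been constructed before.

\subsection{TQFTs for flat connections}
Let $\g$ be the Lie algebra of the simply connected group $G$. Let $\ell\ge3$ be odd and prime to the determinant of the symmetrized Cartan matrix, and put $q=e^{2\pi i/\ell}$.

\begin{thmi}[Theorems \ref{T:exist}, \ref{T:ribbon}, \ref{T:uq} and Proposition \ref{P:trace}]
The category of $u_q(\g)$-modules is the neutral component of a $G$-crossed ribbon category $\cE=\bigoplus_{g\in G}\cE_g$ with a modified trace. The component $\cE_g$ is semisimple when $g$ is regular semisimple. The extension can be chosen to depend measurably on the degrees, and it is then unique up to twisting by a measurable $3$-cocycle.
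\end{thmi}

The proof shows that the obstruction is represented by a Borel function on $G^4$. It therefore comes from Moore's measurable cohomology, which can be computed and vanishes in degree four. The principle that anomalies of continuous symmetries live in such a cohomology theory is familiar in physics and goes back to \cite{DW}. The remaining freedom is that of multiplying the theory by exponentials of the classical Chern--Simons invariant and of the volume of the connection.

\begin{thmi}[Theorems \ref{T:closed}, \ref{T:tqft}, \ref{T:uq}]
The category $\cE$ gives a $(2+1)$-TQFT with finite-dimensional state spaces, for cobordisms with a colored ribbon graph and a flat $G$-connection on its complement. In particular it gives an invariant $Z(M,\rho)\in\C$ of every closed connected oriented $3$-manifold $M$ with a representation $\rho\colon\pi_1M\to G$ whose image contains a regular semisimple element.
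\end{thmi}

This covers every Zariski dense representation. It also covers every closed hyperbolic $3$-manifold with a lift of its holonomy to $SL_2(\C)$, composed with the principal homomorphism to $G$.

\begin{thmi}[Theorems \ref{T:abelian}, \ref{T:dim} and Proposition \ref{P:wilson}]
On abelian connections, $Z$ is the Costantino--Geer--Patureau-Mirand invariant times a Dijkgraaf--Witten factor. The state space of a surface of genus $k\geq2$ with a generic flat connection has dimension $\ell^{(k-1)\dim\g}$. The skein algebra of the quantum group acts on it, and the Frobenius center acts by the traces of the holonomy.
\end{thmi}

For $SL_2$ the dimension is $\ell^{3k-3}$, which is that of the generic irreducible representations of the skein algebra \cite{BW,FKL}.

\subsection{Hermitian structure}
Let $K\subset G$ be the compact form. The following extends the Hermitian TQFTs of \cite{GLPS} from the maximal torus of $K$ to all of $K$.

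\begin{thmi}[Theorems \ref{T:herm}, \ref{T:uq}]
The state space of an unmarked admissible surface with a flat $K$-connection carries a non-degenerate Hermitian form. Reversing a cobordism with a flat $K$-connection gives the adjoint operator.
\end{thmi}

We make no claim that these forms are definite. Our construction of $\cE$ is an existence proof. It gives no closed formula for the associators, and we do not prove that they can be chosen holomorphic or compare $Z$ with the invariants of \cite{BB,McP}.

\subsection{Outline}
Section \ref{S:ext} constructs the crossed extension under general hypotheses. Section \ref{S:ribbon} provides its ribbon structure and modified trace. Section \ref{S:tqft} contains the surgery TQFT and Section \ref{S:herm} its Hermitian structure. In Section \ref{S:ex} we verify the hypotheses for quantum groups and compute the state spaces.

\section{Crossed extensions}\label{S:ext}

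\subsection{Basic input}
Let $H$ be a finite-dimensional factorizable ribbon Hopf algebra over $\C$, and let $\cC$ be its category of finite-dimensional modules. Then $\cC$ is unimodular, its transparent objects are the direct sums of copies of $\unit$, and its Drinfeld center is $\cC\boxtimes\cC^{\rm rev}$. We assume the following.
\begin{itemize}
\item[(H1)] The only invertible object of $\cC$ is $\unit$, and the identity functor has no non-trivial monoidal automorphism.
\item[(H2)] The group $G$ acts on $\cC$ by braided autoequivalences $F_g$, and the action is algebraic in the sense of Section \ref{S:borel}.
\end{itemize}

Let $\Gamma$ be a group with a homomorphism to $G$. An \emph{extension} over $\Gamma$ is a rigid abelian tensor category $\cE=\bigoplus_{g\in\Gamma}\cE_g$ with finite non-zero components and $\cE_1=\cC$, which is $\Gamma$-crossed braided \cite{Tu} and induces the given action and braiding on $\cC$. Thus there are tensor functors $F_g\colon\cE_h\to\cE_{ghg^{-1}}$ and isomorphisms
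\[
c_{X,Y}\colon X\otimes Y\to F_g(Y)\otimes X,\qquad X\in\cE_g .
\]
Equivalences of extensions preserve this structure and are the identity on $\cC$. For $\nu\in Z^3(\Gamma,\C^*)$, the twist $\cE^\nu$ is the degreewise product of $\cE$ with the pointed category $\mathrm{Vec}_\Gamma^\nu$.

\subsection{The obstruction}
We recall the extension theory of Etingof--Nikshych--Ostrik \cite{ENO}, in the form for finite tensor categories due to Davydov--Nikshych \cite{DN1,DN2}.

Invertible $\cC$-module categories, up to equivalence, form a group under $\boxtimes_\cC$. It is isomorphic to the group of classes of braided autoequivalences of $\cC$. Each such category is the category $\cC_A$ of modules over an algebra $A$ in $\cC$, and $\cC_A\boxtimes_\cC\cC_B\simeq\cC_{A\otimes B}$. The two induction functors $\alpha^\pm$ from $\cC$ to $A$-bimodules are equivalences. The autoequivalence $F$ attached to $\cC_A$ is characterized by an isomorphism of tensor functors $\alpha^+\cong\alpha^-F$.

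By (H1), two module equivalences between the same invertible module categories are isomorphic, by an isomorphism unique up to a scalar. We can therefore choose:
\begin{enumerate}
\item for each $g$, an algebra $A_g$ such that $\cE_g=\cC_{A_g}$ corresponds to $F_g$;
\item for each $g,h$, an invertible $(A_g\otimes A_h,A_{gh})$-bimodule, giving an equivalence $\cE_g\boxtimes_\cC\cE_h\to\cE_{gh}$;
\item for each $g,h,k$, an isomorphism $a_{g,h,k}$ between the two resulting $(A_g\otimes A_h\otimes A_k,A_{ghk})$-bimodules.
\end{enumerate}
The pentagon for $a$ commutes up to a scalar $o(g,h,k,l)$.

\begin{theorem}[\cite{ENO,DN2}]\label{T:ENO}
The function $o$ is a $4$-cocycle, and rescaling $a$ by a cochain multiplies it by the coboundary of that cochain. If $o=1$, the chosen data define an extension. Every extension over $\Gamma$ is equivalent to a twist of any given one.
\end{theorem}

The theorem is stated for finite groups in the references. Each construction and each axiom in it, the existence of duals included, involves finitely many degrees at a time. Finiteness of $\Gamma$ serves only to make the direct sum a finite category, and the theorem holds for any group.

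\subsection{Borel extensions}\label{S:borel}
All the data above are finite arrays of complex numbers. A finite linear category is given by the structure constants of an algebra. A right exact functor of one or several variables is given by the matrices of a multimodule. A natural transformation is given by the matrix of a module map, where a tensor product over an algebra is presented as a quotient of the tensor product over $\C$. We call such an array a \emph{code}. The codes of any one kind of structure lie in a countable disjoint union of affine spaces.

Call a subset of such a union \emph{definable} if it is a countable union of constructible sets. For codes of fixed sizes, the assertion that a diagram of natural transformations commutes, or that a transformation is invertible, is a first order statement of linear algebra. By Chevalley's theorem it defines a constructible set. Finite intersections and projections of definable sets are definable. So any condition of the form ``there exist further functors and transformations making these diagrams commute'' is definable. Examples are the conditions that a bimodule is invertible and that two tensor functors are isomorphic.

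The action in (H2) is \emph{algebraic} if the set of pairs $(g,x)$, with $x$ a code of a tensor functor isomorphic to $F_g$, is definable.

\begin{lemma}\label{L:select}
If $E\subset X\times Y$ is definable, the projection $E\to X$ has a Borel section over its image.
\end{lemma}
\begin{proof}
Constructible sets are $\sigma$-compact. So $E=\bigcup_nE_n$ with each $E_n$ a compact subset of one affine space. Send $x$ to the lexicographically least point, in real coordinates, of its fiber in the first $E_n$ for which this fiber is non-empty. On each $E_n$ the successive coordinates of this point are Borel functions of $x$.
\end{proof}

Let $\Gamma$ be a closed subgroup of $G$. A \emph{Borel extension} over $\Gamma$ is an extension together with codes for its components, tensor products, associators and braidings with objects of $\cC$, which are Borel functions of the degrees. Borel equivalences are defined in the same way. We write $H^*_b$ for the group cohomology defined by Borel cochains \cite{Mo}.

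\begin{proposition}\label{P:borel}
\begin{enumerate}
\item For $\Gamma=G$ the three choices above can be made Borel, and then $o$ is Borel.
\item For Borel extensions $\cE,\cE'$ over $\Gamma$ there is a unique $\nu\in H^3_b(\Gamma,\C^*)$ such that $\cE^\nu$ is Borel equivalent to $\cE'$.
\item If $H^2_b(\Gamma,\C^*)=0$, every Borel autoequivalence of a Borel extension is isomorphic to the identity.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the pairs $(g,A)$ such that $A\otimes B$ is Morita equivalent to $\unit$ for some algebra $B$, and $\alpha^+\cong\alpha^-F_g$. They form a definable set by (H2), and it projects onto $G$. Lemma \ref{L:select} gives a Borel map $g\mapsto A_g$.

The quadruples consisting of three algebras $A,B,C$ and an invertible $(A\otimes B,C)$-bimodule form a definable set. Take a Borel section over the triples $(A,B,C)$, and compose it with $(g,h)\mapsto(A_g,A_h,A_{gh})$. This makes the second choice Borel. The third is treated in the same way, using the definable set of bimodule isomorphisms. Finally, the scalar by which the two sides of the pentagon differ is a function of the codes with definable graph. It is therefore Borel.

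(2) The module categories $\cE_g$ and $\cE'_g$ are equivalent, since both correspond to $F_g$. By Lemma \ref{L:select}, choose module equivalences $\Phi_g$ between them in a Borel way. Then choose, again in a Borel way, isomorphisms of balanced module functors
\[
\Phi_g(X)\otimes\Phi_h(Y)\to\Phi_{gh}(X\otimes Y).
\]
They are compatible with the associators up to a Borel $3$-cocycle, which gives $\nu$.

For uniqueness, take a Borel equivalence $\cE^\nu\to\cE$. Select isomorphisms of its components with the identity module functors. Its tensor structure becomes a Borel $2$-cochain with coboundary $\nu^{\pm1}$.

(3) For $\nu=1$ this cochain is a Borel cocycle. Writing it as a coboundary gives a monoidal isomorphism with the identity.
\end{proof}

\subsection{Vanishing of the anomaly}

\begin{lemma}\label{L:coh}
We have $H^4_b(G,\C^*)=0$ and an exact sequence $0\to\C\to H^3_b(G,\C^*)\to\Z\to0$. Moreover $H^2_b(K,\C^*)=0$, and the connecting map $H^3_b(K,\C^*)\to H^4(BK,\Z)=\Z$ is an isomorphism.
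\end{lemma}
\begin{proof}
The exponential sequence $0\to\Z\to\C\to\C^*\to0$ gives a long exact sequence in $H^*_b$. For a Lie group $\Gamma$ we have $H^*_b(\Gamma,\Z)=H^*(B\Gamma,\Z)$ by \cite{Wi}, and $H^*_b(\Gamma,\C)$ is continuous cohomology by \cite{AM}.

Continuous cohomology vanishes in positive degrees for $K$. For $G$, van Est's theorem identifies it with the cohomology of the compact dual of $G/K$, which is the manifold $K$. This is an exterior algebra on one generator of degree $3$ and others of odd degree at least $5$. So $H^3_b(G,\C)=\C$ and $H^4_b(G,\C)=0$.

The space $BG\simeq BK$ is $3$-connected, has $H_4=\Z$, and has no rational homology in odd degrees. By universal coefficients its integral cohomology in degrees $3,4,5$ is $0,\Z,0$. All the claims now follow from the long exact sequence.
\end{proof}

\begin{theorem}\label{T:exist}
Under {\rm(H1)} and {\rm(H2)} there is a Borel extension $\cE$ over $G$. It is unique up to twisting by $H^3_b(G,\C^*)$.
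\end{theorem}
\begin{proof}
By Proposition \ref{P:borel} and Lemma \ref{L:coh}, the cocycle $o$ is the coboundary of a Borel cochain. Divide $a$ by this cochain and apply Theorem \ref{T:ENO}. Codes for the resulting extension are obtained from the algebras and bimodules by linear algebra, since $\cC_A$ is the module category of a smash product with $H$. So the extension is Borel. Uniqueness is Proposition \ref{P:borel}(2).
\end{proof}

We fix such an extension $\cE$ from now on.

\section{Ribbon structure and modified trace}\label{S:ribbon}

\subsection{The ribbon structure}

\begin{lemma}\label{L:rigid}
Consider an extension over any group $\Gamma$.
\begin{enumerate}
\item The monoidal automorphisms of its identity functor are the characters of $\Gamma$.
\item Its graded tensor autoequivalences whose restriction to $\cC$ is isomorphic to the identity form, up to isomorphism, the group $H^2(\Gamma,\C^*)$.
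\end{enumerate}
\end{lemma}
\begin{proof}
A monoidal automorphism is trivial on $\cC$ by (H1). On each component it is then an automorphism of the identity module functor, hence a scalar. These scalars form a character.

An autoequivalence as in (2) restricts to a bimodule autoequivalence of each invertible $\cC$-bimodule $\cE_g$. Such an autoequivalence is given by an invertible object of the center $\cC\boxtimes\cC^{\rm rev}$, so it is isomorphic to the identity. The tensor structure in degrees $g,h$ is then an automorphism of the bimodule equivalence $\cE_g\boxtimes_\cC\cE_h\to\cE_{gh}$, hence a scalar. These scalars form a $2$-cocycle. By the argument for (1), two cocycles give isomorphic functors exactly when they are cohomologous.
\end{proof}

A crossed braided category is \emph{$G$-ribbon} \cite{TV2} if it is pivotal, the $F_g$ are pivotal functors, and the twists $X\to F_g(X)$, $X\in\cE_g$, defined by the positive curls on the left and on the right agree.

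\begin{theorem}\label{T:ribbon}
The category $\cE$ has a unique pivotal structure, and with it $\cE$ is $G$-ribbon.
\end{theorem}
\begin{proof}
Since $\cC$ is pivotal, the double dual of $\cE$ defines a class $\beta\in H^2(G,\C^*)$ by Lemma \ref{L:rigid}. The category $\cE$ is locally finite, has enough projectives, and is unimodular because $\cC$ is. Radford's formula for such categories \cite{SS} says that the fourth dual is monoidally isomorphic to the identity. Hence $\beta^2=1$.

Now $H^2(G,\C^*)=\Hom(H_2(G,\Z),\C^*)$. The Schur multiplier $H_2(G,\Z)$ is $K_2(\C)$ by the theorems of Steinberg and Matsumoto \cite{Mat}, and this group is divisible. So $\beta=1$, and $\cE$ has a pivotal structure.

The group $G$ is perfect, so by Lemma \ref{L:rigid} the identity of $\cE$ has no non-trivial monoidal automorphism. Hence the pivotal structure is unique, and every $F_g$ preserves it. The left and right twists both express their value on $X\otimes Y$ as the same double braiding composed with their values on $X$ and $Y$. Their ratio is thus a monoidal automorphism of the identity, and is trivial.
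\end{proof}

\subsection{Ribbon graphs with flat connections}
A ribbon graph $T$ in an oriented $3$-manifold $M$ is an oriented surface, so it has a front side. Let $\xi$ be a flat principal $G$-bundle on $M\setminus T$. Choose a flat section of $\xi$ along the front of each edge and each coupon. Every closed component is given a coupon. The meridian of an edge then has a holonomy $g\in G$, and we color the edge by an object of $\cE_g$. Changing the section by $h$ changes the color by $F_h$. A coupon is colored by a morphism between the tensor products of the adjacent colors, expressed in the section of the coupon. We call these data a \emph{$G$-graph}, and usually omit $\xi$ from the notation.

Consider $G$-graphs in a cube, with ends on the top and bottom faces and with a section of $\xi$ over the front face. Turaev \cite{Tu} and Turaev--Virelizier \cite{TV2} associate to every $G$-ribbon category a Reshetikhin--Turaev functor $\RT$ on these graphs. It is monoidal and isotopy invariant, and sends crossings to crossed braidings. Changing the section by $h$ changes its value by $F_h$.

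\subsection{The modified trace}
By \cite{GKP}, the projective objects of $\cE$ carry a non-zero right m-trace $\mt$, unique up to a scalar. For $P$ projective and any $X$, the pairing $(f,f')\mapsto\mt_P(ff')$ between $\Hom(X,P)$ and $\Hom(P,X)$ is perfect. Put $\md(P)=\mt_P(\Id_P)$.

For a closed $G$-graph $T\subset S^3$ with an edge of projective color $P$, cut this edge to obtain a graph $T_P$ in a cube. Put $\RT'(T)=\mt_P(\RT(T_P))$.

\begin{proposition}\label{P:trace}
The trace $\mt$ is $G$-invariant and is also a left m-trace. The number $\RT'(T)$ is an isotopy invariant, independent of the edge and of the section.
\end{proposition}
\begin{proof}
The group $G$ acts on the line of right m-traces by a character, which is trivial. Let $X\in\cE_g$ and $f\in\End(X\otimes P)$. The right closure of $c_{X,P}fc_{X,P}^{-1}$ is isotopic to the left closure of $f$, by swinging the closed strand in front of the coupon. This changes the section of the coupon by $g$. Therefore
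\[
\mt(f)=\mt\big(\ptr_R(c_{X,P}fc_{X,P}^{-1})\big)=\mt\big(F_g(\ptr_Lf)\big)=\mt(\ptr_Lf).
\]
Independence of the section is $G$-invariance. Given two cutting points, choose a ball meeting $T$ in two parallel arcs through these points. Its complement defines an endomorphism $f$ of $P\otimes P'$. The two cuts give $\mt(\ptr_Rf)$ and $\mt(\ptr_Lf)$, and both equal $\mt(f)$.
\end{proof}

In particular $\md(P^*)=\md(P)$. A \emph{skein relation} is a linear relation between $G$-graphs which agree outside a ball and whose parts inside the ball satisfy that relation under $\RT$. We always require part of a projective edge to lie outside the ball. Then $\RT'$ respects skein relations.

\section{The surgery TQFT}\label{S:tqft}

We adapt the methods of \cite{CGP,DR,DGGPR} to non-abelian holonomy, under two further hypotheses. The first is the following.
\begin{itemize}
\item[(H3)] There is a non-empty Zariski open set $G'\subset G$, stable under conjugation and inversion, such that $\cE_g$ is semisimple for $g\in G'$.
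\end{itemize}
Elements of $G'$, and loops with holonomy in $G'$, are called \emph{generic}. Finitely many translates of $G'$ always have a common point, because $G$ is irreducible. For $g$ generic, the \emph{Kirby color} is $\Omega_g=\sum_X\md(X)X$, summed over the simple objects of $\cE_g$. For a simple object $V$ of generic degree $h$, define scalars by
\begin{equation}\label{E:Delta}
\sum_{X}\md(X)\ptr_L(\theta_{X\otimes V}^{\pm1})=\Delta_\pm\Id_V ,
\end{equation}
where $X$ runs over the simple objects of $\cE_{h^{-1}}$.
\begin{itemize}
\item[(H4)] For some such $V$ we have $\Delta_+\Delta_-\neq0$.
\end{itemize}
Fix $\sD$ with $\sD^2=\Delta_+\Delta_-$, and put $\delta=\Delta_+/\sD$.

\subsection{Surgery presentations}
Let $M$ be closed and connected, and let $T\subset M$ be a $G$-graph with a projective edge. A \emph{presentation} is a framed link $L=L_1\cup\dots\cup L_m\subset S^3$ with an oriented diffeomorphism $S^3_L\to M$, such that $T$ avoids the surgery tori. Let $L_i^*\subset M$ be the cores of these tori. The longitude of $L_i$ has trivial holonomy, and its meridian is homotopic to $L_i^*$.

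Call $(L,T)$ \emph{generic} if all the cores are generic. In that case choose a section along the front of each $L_i$, color $L_i$ by the Kirby color of its meridian, and put
\[
\br{L,T}=\RT'(L_\Omega\cup T).
\]
By Proposition \ref{P:trace}, this does not depend on the sections or on orientations. Moving an edge of $T$ through $L_i^*$ amounts to sliding it over $L_i$.

\begin{lemma}\label{L:slide}
Two generic pairs which differ by sliding an edge over a component of $L$ have the same value.
\end{lemma}
\begin{proof}
The slide takes place in a thickened annulus, and $\xi$ has a section over its front. Both graphs are planar there, so we may compute in the pivotal category $\cE$. Let the edge have color $Y\in\cE_h$, and let the component have degree $g$ before the slide and $gh$ after it. For $X\in\cE_g$ simple,
\[
\Id_{X\otimes Y}=\sum_{X'}\md(X')\sum_\alpha x_\alpha x^\alpha .
\]
Here $X'$ runs over the simple objects of $\cE_{gh}$, and $x_\alpha\colon X'\to X\otimes Y$ and $x^\alpha\colon X\otimes Y\to X'$ are dual bases for $\mt$. Insert this identity and move one coupon around the annulus until it meets the other. By the partial trace property, bending the $Y$ legs turns the two bases into dual bases of $\Hom(X'\otimes Y^*,X)$ and $\Hom(X,X'\otimes Y^*)$. Summing over $X$ with weights $\md(X)$ gives $\Id_{X'\otimes Y^*}$. What remains is the slid graph with color $\Omega_{gh}$.
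\end{proof}

Let $P$ be the color of a projective edge of $T$, and let $V$ be simple of generic degree $h$. The epimorphism $\Id_P\otimes\ev_V$ has a section $s$. Replace a segment of the edge by the graph of $(\Id_P\otimes\ev_V)s$, which is a skein relation. The new $V$-colored arc bounds a thin disk, and we call it a \emph{finger}. A finger can be dragged along any path and pushed through a core $L_i^*$. This changes the holonomy of $L_i^*$ from $a$ to a conjugate of $ah^{\pm1}$, for suitable sections, and leaves the other cores unchanged. So any pair $(L,T)$ can be made generic by fingers. We define $\br{L,T}$ as the value of the resulting pair.

\begin{proposition}\label{P:bracket}
The number $\br{L,T}$ is well defined. It is invariant under isotopies of $T$ in $M$, skein relations and handle slides of $L$. Adding to $L$ a distant unknot with framing $\pm1$ multiplies it by $\Delta_\pm$, and $\Delta_\pm$ does not depend on $V$.
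\end{proposition}
\begin{proof}
Take two generic pairs obtained from $(L,T)$ by fingers and isotopies in $M$. They are joined by finitely many steps of three kinds: isotopies of $M$ preserving the cores, insertions or removals of fingers away from the cores, and passages of one edge through one core. Only the third kind needs attention, since the intermediate pairs need not be generic.

Attach $m$ further fingers, of degrees $h_1,\dots,h_m$, to an unused segment of a projective edge of $T$. Push the $i$-th through $L_i^*$. Carry these fingers along the sequence, away from the balls in which the steps take place. At every stage the holonomy of $L_i^*$ is conjugate to $ah_i^{\pm1}$, where $a$ lies in a finite set that does not depend on $h_1,\dots,h_m$. So the $h_i$ can be chosen to make every stage generic, and Lemma \ref{L:slide} shows that the value is constant along the sequence. At its two ends the extra fingers can be withdrawn one at a time through generic pairs. This proves that $\br{L,T}$ is well defined and isotopy invariant.

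For a skein relation, isotope its ball away from the cores and use fingers that avoid the ball.

Sliding $L_i$ over $L_j$ replaces $L_j^*$ by a band sum of $L_j^*$ and $L_i^*$, and keeps the other cores. Push fingers through the two loops of a neighborhood of the union of $L_i^*$, $L_j^*$ and the band. Choosing first $h_i$ and then $h_j$, we can make all three curves generic. Now regard $L_i$ as a linear combination of colored knots and apply Lemma \ref{L:slide}.

Finally, push a finger of color $V$ through the core of a distant unknot with framing $\pm1$. The resulting tangle is the left side of \eqref{E:Delta}, so the value is multiplied by the scalar $\Delta_\pm$ defined by $V$. Some graphs have non-zero value, so this scalar is independent of $V$.
\end{proof}

\subsection{The $3$-manifold invariant}
A closed connected $(M,T)$ is \emph{admissible} if $T$ has a projective edge or $M\setminus T$ contains a generic loop. If $L_1^*$ is generic and $T$ has a projective edge, then by construction
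\begin{equation}\label{E:surg}
\br{L,T}=\br{L\setminus L_1,\;T\cup(L_1)_\Omega}.
\end{equation}
The right side makes sense for any $T$, because Kirby colors are projective. If $T$ has no projective edge, we use only presentations with $L_1^*$ generic and take \eqref{E:surg} as a definition. Every framed knot in $M\setminus T$ is the first core of some presentation. For $n\in\Z$ put
\[
Z(M,T,n)=\sD^{-1-m}\,\delta^{\,n-\sigma(L)}\br{L,T},
\]
where $\sigma(L)$ is the signature of the linking matrix. We omit $n$ when it is zero.

\begin{theorem}\label{T:closed}
The number $Z(M,T,n)$ is an invariant of the admissible triple $(M,T,\xi)$ and of $n$.
\end{theorem}
\begin{proof}
Two presentations of $(M,T)$ are related by isotopies, slides of edges or components over components, and addition or removal of distant unknots with framing $\pm1$ \cite{RT,CGP}. These moves carry the bundle along. If $T$ has a projective edge, invariance follows from Proposition \ref{P:bracket}.

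Otherwise, the same argument applied to the graph $T\cup(L_1)_\Omega$ shows that $Z$ depends at most on the framed knot $L_1^*$. Two such knots can be made disjoint, and are then the first two cores of one presentation. By \eqref{E:surg}, each of the two definitions equals the value obtained by coloring both $L_1$ and $L_2$ with Kirby colors.
\end{proof}

We extend $Z$ multiplicatively to disjoint unions.

\begin{remark}\label{R:twist}
Replacing $\cE$ by $\cE^\nu$ multiplies $Z$ by the surgery invariant of $\mathrm{Vec}_G^\nu$. For empty $T$ this is the Dijkgraaf--Witten factor, the value of $\nu$ on the class of $M$ in $H_3(G,\Z)$ \cite{TV3}. In Lemma \ref{L:coh}, the subgroup $\C$ consists of the exponentials of multiples of the volume class, and the Cheeger--Chern--Simons class maps to a generator of $\Z$.
\end{remark}

\subsection{Cutting along spheres}
For $P\in\cC$ projective, let $x_i\in\Hom(\unit,P)$ and $x^i\in\Hom(P,\unit)$ be dual bases for $\mt$. Let $P_\unit$ be the projective cover of $\unit$. By unimodularity, for $P_\unit$ these bases consist of single maps $\eta$ and $\epsilon$. For every other indecomposable projective they are empty.

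\begin{lemma}\label{L:kill}
Let $h$ be generic. A strand of color $P$, encircled by a $0$-framed meridian of color $\Omega_h$, evaluates to
\[
\kappa_P=\sD^2\sum_iF_h(x_i)\,x^i\colon P\to F_h(P).
\]
\end{lemma}
\begin{proof}
Sliding a parallel strand of color $Y\in\cC$ over the meridian does not change the degree $h$. The computation in Lemma \ref{L:slide} therefore gives
\[
(\kappa_P\otimes\Id_Y)\,c_{Y,P}\,c_{P,Y}=\kappa_P\otimes\Id_Y .
\]
The tensor product is exact, so the image of $\kappa_P$ is transparent. It is thus a sum of copies of $\unit$. By naturality in $P$ we get $\kappa_P=\zeta\sum_iF_h(x_i)x^i$, with a scalar $\zeta$ independent of $P$.

To find $\zeta$, take $T\subset S^3$ with $\RT'(T)\ne0$ and present $S^3$ by a distant $0$-framed Hopf link $L$. Theorem \ref{T:closed} gives $\br{L,T}=\sD^2\RT'(T)$. We compute this number again. Slide a finger of color $V$ over $L_1$, and slide another finger over $L_2$ so that $L_2$ acquires degree $h$. Then $L_2$ encircles a pair of strands $X\otimes V$, where $X$ occurs in the Kirby color of $L_1$. Apply the formula for $\kappa$. Only $X\cong V^*$ contributes, and for it $\sum x_ix^i$ is $\md(V)^{-1}$ times a cap followed by a cup. This factor cancels the weight $\md(V^*)$, and both fingers can then be retracted. Hence $\br{L,T}=\zeta\,\RT'(T)$.
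\end{proof}

\begin{lemma}\label{L:cut}
Let $S\subset M$ be a sphere meeting $T$ transversally in one edge, of projective color $P\in\cC$. Cut along $S$, and cap off with two balls containing the coupons $x_i$ and $x^i$, to obtain $(M_S,T_i)$. Then
\[
Z(M,T)=\sD\sum_iZ(M_S,T_i).
\]
\end{lemma}
\begin{proof}
Suppose that $S$ separates. Present the two sides in complementary balls of $S^3$, with fingers on each side. The two balls evaluate to maps $f\colon\unit\to P$ and $f'\colon P\to\unit$, and
\[
\mt(ff')=\sum_i\mt(fx^i)\,\mt(x_if').
\]
The factor $\sD$ comes from the extra connected component.

If $S$ does not separate, join the two loose ends in $M_S$ by an arc. Then $M$ is obtained from $M_S$ by surgery on a $0$-framed meridian of this arc. Make this meridian generic with a finger, apply Lemma \ref{L:kill}, and retract the finger. The extra surgery component contributes $\sD^{-1}\sD^2$ and does not change the signature.
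\end{proof}

\subsection{The $(2+1)$-TQFT}
A \emph{decorated surface} is a closed oriented surface with colored framed points, a flat bundle on their complement, and a Lagrangian subspace of its first real homology. A \emph{decorated cobordism} is a cobordism with a $G$-graph, an identification of its boundary data (the bundle included) with those of two decorated surfaces, and an integer. Either is \emph{admissible} if each component contains a projective color or a generic loop. Gluing, with the usual Maslov index correction of the integer \cite{DR,GLPS}, makes the admissible ones into a rigid symmetric monoidal category $\mathrm{Cob}_G$.

Following \cite{BHMV}, let $\V(\Sigma)$ be the span of $\mathrm{Cob}_G(\emptyset,\Sigma)$, modulo the vectors that pair to zero under $Z$ with all of $\mathrm{Cob}_G(\Sigma,\emptyset)$. Then $\V$ is a functor, $\V(\emptyset)=\C$, and the natural maps $\V(\Sigma)\otimes\V(\Sigma')\to\V(\Sigma\sqcup\Sigma')$ are injective.

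\begin{theorem}\label{T:tqft}
Under {\rm(H1)--(H4)}, $\V$ is a symmetric monoidal functor from $\mathrm{Cob}_G$ to finite-dimensional vector spaces. Its value on closed manifolds is $Z$.
\end{theorem}
\begin{proof}
Skein relations, Equation \eqref{E:surg} and Lemma \ref{L:cut} hold in every closure of a cobordism, and so they hold in $\V(\Sigma)$ up to non-zero factors. The powers of $\delta$ in these factors depend only on the underlying manifolds and Lagrangians, and not on the closure. This is Wall's non-additivity formula, used exactly as in \cite{DR,DGGPR}.

Let $M_0$ be any connected manifold with boundary $\Sigma\ne\emptyset$. We claim that $\V(\Sigma)$ is spanned by $G$-graphs in $M_0$ having a projective edge. Start with any admissible cobordism. By \eqref{E:surg} we may assume that each component has a projective edge. Projective objects are also injective. So the identity of a projective $P$ factors through $\Id_P\otimes\epsilon$, and also through $\Id_P\otimes\eta$. We can therefore grow from any projective edge a tail of color $P_\unit$ ending in $\epsilon$, or one ending in $\eta$. Lemma \ref{L:cut}, read backwards, now joins the components by connected sums. The resulting connected manifold is obtained from $M_0$ by surgery on a link. Make the cores generic with fingers and apply \eqref{E:surg}. This proves the claim.

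For $\Sigma\sqcup\Sigma'$, take $M_0$ to be a connected sum of manifolds bounding $\Sigma$ and $\Sigma'$. Isotope a projective edge across the separating sphere, and fuse all the strands crossing it into one edge. Its color is projective, and has degree $1$ because the sphere is simply connected. Lemma \ref{L:cut} shows that $\V(\Sigma)\otimes\V(\Sigma')\to\V(\Sigma\sqcup\Sigma')$ is surjective.

For $\Sigma$ connected, take a handlebody and a system of disks cutting it into a ball. Isotope a projective edge across each disk, fuse the strands there, and decompose their color into indecomposable projectives. The degree is the holonomy of the boundary of the disk, so only finitely many colors occur. The rest of the graph evaluates to one coupon, which lies in a finite-dimensional space. If there are no disks, first grow a tail and keep its end outside the ball. Thus $\V(\Sigma)$ is finite-dimensional.
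\end{proof}

In particular, the stabilizer of a flat bundle in the mapping class group acts projectively on the state space, once mapping classes are lifted to the bundle. The trace of the corresponding operator is the invariant of the mapping torus.

\section{Hermitian structure}\label{S:herm}

We add one hypothesis.
\begin{itemize}
\item[(H5)] There is an antilinear contravariant tensor autoequivalence $J$ of $\cC$ with $J(c_{X,Y})=c_{JX,JY}^{-1}$, $J^2\cong\Id$, and $JF_k\cong F_kJ$ for $k\in K$.
\end{itemize}
Let $\cE_K=\bigoplus_{k\in K}\cE_k$.

\begin{proposition}\label{P:J}
The functor $J$ extends to an antilinear contravariant graded tensor autoequivalence of $\cE_K$. It inverts the crossed braiding, preserves the pivotal structure, and satisfies $J^2\cong\Id$. After rescaling $\mt$, we have $\mt(Jf)=\overline{\mt(f)}$.
\end{proposition}
\begin{proof}
Let $\mathcal F$ be a Borel extension over $K$. Let $\mathcal F^\dagger$ be the complex conjugate of its opposite category, with the inverse associator and inverse crossed braiding. Identify its neutral component with $\cC$ by $J$. By (H5), $\mathcal F^\dagger$ is again an extension over $K$. It is Borel, because its codes are obtained by linear algebra and complex conjugation. We have Borel equivalences
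\[
\mathcal F^{\dagger\dagger}\simeq\mathcal F,\qquad(\mathcal F^\mu)^\dagger\simeq(\mathcal F^\dagger)^{\bar\mu^{-1}}.
\]
Under the exponential map $w\mapsto e^{2\pi iw}$, the map $z\mapsto\bar z^{-1}$ corresponds to $w\mapsto\bar w$, which fixes $\Z$. By Lemma \ref{L:coh}, it therefore acts trivially on $H^3_b(K,\C^*)\cong\Z$.

By Proposition \ref{P:borel}, $\cE_K^\dagger\simeq\cE_K^\nu$ for some $\nu$. Applying $\dagger$ again gives $\cE_K\simeq\cE_K^{\nu^2}$. The class of a twist is unique and $\Z$ has no torsion, so $\nu=1$. This gives a Borel extension of $J$. Its square is isomorphic to the identity, by Proposition \ref{P:borel}(3) and Lemma \ref{L:coh}. Since $K$ is perfect, Lemma \ref{L:rigid} shows that this isomorphism is unique, so that it commutes with the $F_k$. The same lemma shows that $J$ preserves the pivotal structure.

The functional $f\mapsto\overline{\mt(Jf)}$ is an m-trace on $\cE_K$, so it equals $\lambda\mt$ for some scalar $\lambda$. From $J^2\cong\Id$ we get $|\lambda|=1$. Multiply $\mt$ by a square root of $\lambda$.
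\end{proof}

Let $M$ be a decorated cobordism with a flat $K$-bundle. Define $M^\dagger$ by reversing the orientation of $M$, the directions of the edges and the sign of the integer. We keep the bundle and the front sides, and apply $J$ to all colors. In a cube this is the reflection exchanging top and bottom, so $\RT(T^\dagger)=J\,\RT(T)$ by Proposition \ref{P:J}. The isomorphism $J^2\cong\Id$ gives a skein equivalence between $M^{\dagger\dagger}$ and $M$.

\begin{theorem}\label{T:herm}
Assume {\rm(H1)--(H5)}. For closed admissible $M$ with a flat $K$-bundle, $Z(M^\dagger)=\overline{Z(M)}$. For an unmarked admissible surface $\Sigma$ with a flat $K$-bundle, the formula
\[
\br{[M_1],[M_2]}=Z(M_1^\dagger\circ M_2),
\]
for cobordisms $M_1,M_2$ with flat $K$-bundles, defines a non-degenerate Hermitian form on $\V(\Sigma)$. For a cobordism $M$ with a flat $K$-bundle between such surfaces,
\[
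\br{x,\V(M)y}=\br{\V(M^\dagger)x,y}.
\]
\end{theorem}
\begin{proof}
The group $K$ is Zariski dense in $G$, so all fingers can be given degrees in $K$. We have $\md(JX)=\overline{\md(X)}$. Hence $\br{L,T}$ is conjugated when the pair is replaced by its reflection. Applying $J$ to \eqref{E:Delta} gives $\overline{\Delta_+}=\Delta_-$. So $\sD$ is real and $|\delta|=1$. Reflection changes the sign of $\sigma(L)$, and the first claim follows.

By the proof of Theorem \ref{T:tqft}, $\V(\Sigma)$ is spanned by handlebodies whose graph is a spine. The complement of a spine retracts onto $\Sigma$, so these cobordisms carry flat $K$-bundles. For the same reason their reversals span the dual space. By the first claim the displayed formula has Hermitian symmetry. It is well defined in the second variable, hence in both, and it is non-degenerate. The last identity follows from $(M^\dagger\circ M_1)^\dagger=M_1^\dagger\circ M^{\dagger\dagger}$.
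\end{proof}

\section{Examples from quantum groups}\label{S:ex}

\subsection{The small quantum group}
Let $\g$, $\ell$ and $q$ be as in the introduction. Let $L_R$ be the root lattice, with short roots of squared length $2$. Let $r$ be the rank and $N$ the number of positive roots. The small quantum group $H=u_q(\g)$ is a factorizable ribbon Hopf algebra, and its weights lie in $L_R/\ell L_R$. We use two standard descriptions of $\cC$.

First, let $U_q$ be Lusztig's quantum group. The quantum Frobenius embeds $\Rep G$ in $\Rep U_q$ as a transparent subcategory, and $\cC$ is the de-equivariantization \cite{AG,DEN}. So $G$ acts on $\cC$ by braided autoequivalences, with equivariantization $\Rep U_q$. The quantum function algebra is a finite projective module over its central subalgebra $\mathcal O(G)$ \cite{DL}. The functor $F_g$ is the cotensor product with its fiber at $g$, and the tensor structure of $F_g$ is the multiplication of that fiber.

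Second, let $\cD$ be the ribbon category of weight modules over the unrolled quantum group. It is graded by $\Gamma=\mathfrak h^*/L_R$, and it is relative modular with respect to the one-dimensional modules $\sigma(\ell\beta)$, $\beta\in L_R$ \cite{DGP}. In particular its stabilization coefficients, given by \eqref{E:Delta}, are non-zero. If $2\br{\gamma,\alpha}\notin\Z$ for all roots $\alpha$, then $\cD_\gamma$ is semisimple. Its simple objects are the modules $V_\lambda$, $\lambda\in\gamma$, with characters
\begin{equation}\label{E:char}
e^\lambda\prod_{\alpha>0}\big(1+e^{-\alpha}+\dots+e^{-(\ell-1)\alpha}\big).
\end{equation}

The $\sigma(\ell\beta)$ generate a Tannakian subcategory of $\cD$. Let $\cD'$ be the de-equivariantization, that is, the category of finitely generated modules over the algebra $\bigoplus_\beta\sigma(\ell\beta)$. Its neutral component is $\cC$, and the resulting torus action on $\cC$ is the restriction of the action of $G$ \cite{AG}. Define a homomorphism onto the maximal torus of $G$ by
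\[
\tau\colon\Gamma\to G,\qquad\tau(\gamma)=\exp(4\pi i\gamma),
\]
identifying $\mathfrak h^*$ with $\mathfrak h$ by the form. The double braiding of $\sigma(\ell\beta)$ with $\cD_\gamma$ is $q^{2\br{\gamma,\ell\beta}}=\beta(\tau(\gamma))$. So the usual construction \cite[Section 4.4]{DGNO} makes $\cD'$ an extension over $\Gamma$, acting through $\tau$. (With the opposite convention for the action, replace $\tau$ by its inverse.) The free module functor $\cD\to\cD'$ preserves the evaluation of graphs. It induces a bijection from $\sigma$-orbits of simple objects to simple objects.

\begin{theorem}\label{T:uq}
The category of $u_q(\g)$-modules satisfies {\rm(H1)--(H5)}, with $G'$ the set of regular semisimple elements.
\end{theorem}
\begin{proof}
A character of $H$ kills the root vectors. So it sends each $K_i$ to a scalar whose square and $\ell$-th power are both $1$, and it is trivial. A central grouplike element is some $K_\beta$ with $\br{\beta,L_R}\subset\ell\Z$, and is trivial by the assumption on $\ell$. This proves (H1).

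The fibers of the quantum function algebra have structure constants that are regular functions of $g$ on each set of a finite open cover of $G$. This proves (H2).

Let $\tau^*\cE$ be the extension over $\Gamma$ with components $\cE_{\tau(\gamma)}$. By Theorem \ref{T:ENO} there is a $3$-cocycle $\nu$ on $\Gamma$ with
\begin{equation}\label{E:compare}
\tau^*\cE\simeq(\cD')^\nu .
\end{equation}
Both sides are ribbon. By Lemma \ref{L:rigid} their pivotal structures differ by a character of $\Gamma$. This character multiplies the left and right twists by inverse factors, so its square is trivial. Since $\Gamma$ is divisible, it is trivial. Thus \eqref{E:compare} is a ribbon equivalence, and we may normalize the m-traces to agree.

The element $\tau(\gamma)$ is regular exactly when $2\br{\gamma,\alpha}\notin\Z$ for all roots $\alpha$. Every regular semisimple element is conjugate to such a $\tau(\gamma)$, and the functors $F_g$ identify conjugate components. This proves (H3). The scalars \eqref{E:Delta} equal $1$ in $\mathrm{Vec}_\Gamma^\nu$, so they are the same for $\cE$ as for $\cD$. This proves (H4).

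For (H5) we use the antilinear anti-involution $\dagger$ of \cite[Section 7]{GLPS}. It exchanges $E_i$ and $F_i$, inverts $K_i$, reverses the coproduct, and sends the $R$-matrix to $R_{21}^{-1}$. Let $JX$ be the antidual of $X$, with action $(xf)(v)=f(x^\dagger v)$. Then $J(X\otimes Y)=JY\otimes JX$, and composing with the braiding makes $J$ a tensor functor. The formula for $R$ gives $J(c)=c^{-1}$. The functor $J^2$ is the identity, and its tensor structure is a composite of two braidings or inverse braidings. Using the twist if necessary, $J^2\cong\Id$.

The map $\dagger$ extends to $U_q$ by exchanging the divided powers of $E_i$ and $F_i$. Under the quantum Frobenius it covers the anti-involution $g\mapsto g^*$ of $G$ that exchanges the Chevalley generators. So $J$ acts on $\Rep U_q$, preserves $\Rep G$, and acts there through the automorphism $g\mapsto(g^*)^{-1}$. On the de-equivariantization this gives $JF_g\cong F_{(g^*)^{-1}}J$. The fixed group of this automorphism is $K$.
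\end{proof}

\subsection{Abelian connections and Wilson loops}
Let $\mathsf N(M,\omega)$ be the Costantino--Geer--Patureau-Mirand invariant of $\cD$, normalized as in \cite{DR,DGP}.

\begin{theorem}\label{T:abelian}
There is a class $\nu\in H^3(\Gamma,\C^*)$ such that, for every closed connected $M$ and every $\omega\in H^1(M;\Gamma)$ for which $\tau\omega$ has a generic loop,
\[
Z(M,\tau\omega)=\mathsf N(M,\omega)\,\br{\nu,\omega_*[M]}.
\]
\end{theorem}
\begin{proof}
The invariant $\mathsf N$ satisfies the skein and surgery relations. So it is computed by the recipe of Section \ref{S:tqft}, with fingers whose degrees lie in $\Gamma$. The same presentation computes $Z$. By \eqref{E:compare}, its value in $\cE$ is the product of its values in $\cD$ and in $\mathrm{Vec}^\nu_\Gamma$. The second factor is identified in Remark \ref{R:twist}.
\end{proof}

\begin{proposition}\label{P:wilson}
Let $\Sigma$ be an unmarked admissible surface with flat bundle $\xi$. The skein algebra of $\Sigma$ with colors in $\Rep U_q$ acts on $\V(\Sigma)$. An oriented knot colored by the Frobenius pullback of $W\in\Rep G$ acts by the trace in $W$ of the holonomy of $\xi$ along it.
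\end{proposition}
\begin{proof}
An object of $\Rep U_q$ is a $G$-equivariant object of $\cC$. So it colors an edge independently of the choice of section, and a graph in $\Sigma\times[0,1]$ with such colors is a $G$-graph for the bundle $\xi$. The forgetful functor to $\cC$ is ribbon, so skein relations are respected. The pullback of $W$ is the object $W\otimes\unit$, with $G$ acting on $W$. Its strands braid trivially with everything, and the coupon that closes the knot is the holonomy matrix.
\end{proof}

\subsection{Dimensions of state spaces}

\begin{lemma}\label{L:mult}
For generic $g$, the category $\cE_g$ has $\ell^r$ simple objects. If $X,Y,Y''$ are simple objects of generic degrees whose product is $1$, then
\[
\dim\Hom(\unit,X\otimes Y\otimes Y'')=\ell^{N-r}.
\]
\end{lemma}
\begin{proof}
By \eqref{E:compare}, the simple objects in degree $\tau(\gamma)$ are the $V_\lambda$ with $\lambda$ taken modulo $\ell L_R$. This gives the first claim. Tensoring $V_\lambda$ with $W\in\cC$ gives $\bigoplus_\mu V_{\lambda+\mu}$, summed over the weights of $W$. The group $G$ has no non-trivial finite quotient, so it fixes the class of $W$ in the Grothendieck group. The same rule therefore holds in every generic degree.

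The factors of \eqref{E:char} that correspond to simple roots show that the weights of $V_\lambda$ are equidistributed modulo $\ell L_R$. So for every generic simple $X$, each class occurs $\ell^{2N-r}$ times among the weights of $X^*\otimes X\in\cC$. For simple objects $Y,Y'$ of the same generic degree we get
\[
\dim\Hom(X\otimes Y,X\otimes Y')=\dim\Hom(Y,X^*\otimes X\otimes Y')=\ell^{2N-r}.
\]
Let $v_Y$ be the vector of multiplicities of the simple objects in the semisimple object $X\otimes Y$. The equation says that $v_Y\cdot v_{Y'}$ is independent of $Y$ and $Y'$. Hence $|v_Y-v_{Y'}|^2=0$. So the dimension in the statement does not depend on $Y$, and by cyclic symmetry it is a constant $c$. Finally $\ell^rc^2=\ell^{2N-r}$.
\end{proof}

In particular $\cE$ is relative $G$-spherical in the sense used in \cite{GP,GLPS}, with the constant map $\mathsf b=\ell^{-N-r}$.

\begin{theorem}\label{T:dim}
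Let $\Sigma$ be a closed connected unmarked surface of genus $k\ge2$ with a flat $G$-bundle. Suppose that the curves of some pants decomposition have regular semisimple holonomy. Then
\[
\dim\V(\Sigma)=\ell^{(k-1)\dim\g}.
\]
\end{theorem}
\begin{proof}
Take the handlebody in which the $3k-3$ curves bound disks, and fuse the strands of a graph across these disks. As in the proof of Theorem \ref{T:tqft}, we obtain a surjection
\[
\bigoplus_{(X_e)}\ \bigotimes_v\Hom(\unit,X_{v,1}\otimes X_{v,2}\otimes X_{v,3})\longrightarrow\V(\Sigma).
\]
Here $X_e$ runs over the simple colors of each edge $e$ of the dual trivalent graph. The $X_{v,j}$ are the colors adjacent to the vertex $v$, expressed in a section at $v$.

Pair such a vector with a similarly colored graph in the mirror handlebody. The doubled disks are spheres, and each meets the graph in a projective pair $X_e\otimes X_e'^*$. Apply Lemma \ref{L:cut} to all of them. The result vanishes unless $X_e\cong X'_e$ for all $e$. In that case it is a non-zero multiple of the product, over the vertices, of the perfect pairings defined by $\mt$. So the surjection is injective. By Lemma \ref{L:mult},
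\[
\dim\V(\Sigma)=\ell^{r(3k-3)}\,\ell^{(N-r)(2k-2)}=\ell^{(k-1)(r+2N)}.\qedhere
\]
\end{proof}

\end{document}
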